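\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newcommand{\theoremname}{Theorem}
\newtheorem*{namedtheorem}{\theoremname}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{remark}
\newtheorem{rk}[theo]{Remark}
\newtheorem{ex}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\cM}{\overline{\mathcal{M}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
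\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}

\title[Subvarieties of small codimension in $M_g$]{Subvarieties of small codimension in the moduli space of curves are of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harris, Mumford and Eisenbud proved that the moduli space $M_g$ of curves of genus $g\geq 24$ is of general type. This leads one to ask how large a subvariety of $M_g$ can be without being of general type.

We prove that every subvariety of $M_g$ of codimension at most $(g-37)/18$ is of general type. The linear growth of this bound is optimal. The proof combines a bound on families of pencils, a gluing construction and an estimate of the conormal sheaf.
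\end{abstract}

\maketitle
\tableofcontents

We work over $\C$. Varieties and subvarieties are irreducible. A variety is \emph{of general type} if its smooth projective models have a big canonical class. Divisor classes have rational coefficients.

\section{Introduction}

\subsection{Where does the question come from?}

\subsubsection{The Kodaira dimension of $M_g$}

Severi used families of nodal plane curves to show that $M_g$ is unirational for $g\leq 10$. In large genus the situation is the opposite one: $M_g$ is of general type for $g\geq 24$ by the work of Harris, Mumford and Eisenbud \cite{HM,EH}, and for $g=22,23$ by the work of Farkas, Jensen and Payne \cite{FJP}. In particular no rational curve passes through a general point of $M_g$. Farkas recently made this quantitative, by estimating the smallest genus of a curve through a general point \cite{Far}.

\subsubsection{Subvarieties}

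These results concern the general curve. Special curves can be written down with many free parameters. For instance, the curves admitting a map of degree $5$ to $\PP^1$ form a unirational subvariety of $M_g$ \cite{AC2}, of codimension $g-8$ when $g\geq 8$. Hence the following question: \emph{what is the smallest codimension $c(g)$ of a subvariety of $M_g$ which is not of general type?}

For the moduli space $A_g$ of principally polarized abelian varieties, Weissauer \cite{Wei}, following work of Freitag, proved that all subvarieties of codimension at most $g-13$ are of general type. For $M_g$, the theorems of Viehweg--Zuo and Campana--P\u{a}un \cite{VZ,CP} show that the base of a family of smooth curves with maximal variation is of \emph{logarithmic} general type. This does not bound $c(g)$, since it also applies to unirational families. Lang's conjecture \cite{Lan} predicts that for $g\geq 22$ the subvarieties which are not of general type lie in a proper closed subset, but says nothing about its dimension. As far as we know, the only lower bound in the literature is $c(g)\geq 1$, and even the case of divisors was open.

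\subsubsection{Two obstacles}

The method of Harris and Mumford compares the canonical class of $\Mbar_g$ with an effective divisor of small slope, namely the divisor of curves whose gonality is not maximal. If one tries to apply it to a subvariety $V$, two things go wrong. First, $V$ may be contained in this divisor. Second, the singularities of $V$ and the way it meets the boundary are arbitrary, so that the adjunction formula does not give the canonical class of a smooth model.

\subsection{Notations and results}

We denote by $\cM_g$ the stack of stable curves of genus $g$ and by $\Mbar_g$ its coarse space. As usual $\lambda$ is the Hodge class, $\delta_0,\dots,\delta_{\lfloor g/2\rfloor}$ are the classes of the boundary divisors of the stack, $\delta$ is their sum and $\kappa=12\lambda-\delta$. We keep the same letters for the pull-backs of these classes. On a smooth projective variety we write $A\succeq A'$ if $A-A'$ is pseudo-effective.

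\begin{named}{Theorem \ref{theo_main}}
Let $V\subset M_g$ be a subvariety of codimension $c$. If $g\geq 18c+37$, then $V$ is of general type.
\end{named}

No assumption is made on the singularities of $V$ or on the curves it parametrizes. Together with the example above, the theorem determines the order of magnitude of $c(g)$: for $g\geq 37$,
\[ \frac{g-37}{18}<c(g)\leq g-8 . \]
The same bounds hold for the smallest codimension of a uniruled, or of a unirational, subvariety. We do not know the optimal constant.

The first obstacle is removed by the following inequality. It says that the Harris--Mumford bound survives on every subvariety, up to an error controlled by the codimension.

\begin{named}{Theorem \ref{theo_slope}, simplified form}
Let $g\geq 7$, let $V\subset M_g$ be a subvariety of codimension $c\leq g-3$, and let $Y$ be a resolution of its closure in $\Mbar_g$. If $n\geq c$ and $g+n$ is odd, then on $Y$
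\[ \left(6+\frac{12}{g+n+1}\right)\lambda+\left(\frac{n}{g-1}+\frac{n^2}{2(g-1)^2}\right)\kappa\ \succeq\ \delta . \]
\end{named}

Here is an outline of the proofs. Let $C$ be a general curve of $V$. A family of pencils on $C$ of larger dimension than expected produces quadratic differentials which are conormal to $V$. For $V=M_g$ this is the infinitesimal argument of Arbarello and Cornalba \cite{AC1}. We observe that such a differential determines its pencil up to finitely many choices, so that $c$ bounds the dimension of the family (lemma \ref{lem_pencils}). It follows that gluing $n\geq c$ general pairs of points of $C$ gives a nodal curve outside the Harris--Mumford divisor (proposition \ref{prop_gluing}). This way of using a dimension bound on pencils is due to Aprodu \cite{Apr}, in his work on Green's conjecture. Averaging over the positions of the glued points gives theorem \ref{theo_slope}.

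To remove the second obstacle, we view the logarithmic cotangent sheaf of $Y$, generically, as a quotient of the bundle of quadratic differentials. We bound the kernel using the nefness of the relative dualizing sheaf, in the spirit of Arakelov \cite{Ara} and Xiao \cite{Xia}. Automorphisms of stable curves enter through their ages, as in the Reid--Tai analysis of \cite{HM}. For a subvariety we need a quantitative form of this analysis, which is lemma \ref{lem_age}.

Section \ref{sec_classes} fixes the setting and defines the averaging operation. Theorem \ref{theo_slope} is proved in section \ref{sec_slope}, and theorem \ref{theo_main} in section \ref{sec_canonical}. The estimates on automorphisms are postponed to section \ref{sec_lemmas}.

\subsection{Some applications}

\begin{ex}
For $g\geq 55$ every irreducible divisor of $M_g$ is of general type. This includes the divisor of curves with a vanishing theta-null and the Gieseker--Petri divisors.
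\end{ex}

\begin{ex}
Let $M^r_{g,d}$ be the locus of curves carrying a $g^r_d$, and assume that $\rho=g-(r+1)(g-d+r)$ is negative. By Steffen's theorem \cite{Ste}, every component of $M^r_{g,d}$ has codimension at most $-\rho$. Hence all its components are of general type as soon as $-\rho\leq (g-37)/18$, whatever $r$ and $d$ are.
\end{ex}

\begin{ex}
Let $d\geq 5$ and $d-2\leq g\leq\binom{d-1}{2}$. The Severi variety of irreducible nodal plane curves of degree $d$ and genus $g$ is irreducible of dimension $3d+g-1$ \cite{Har}, and its image in $M_g$ has codimension $\max(0,2g-3d+6)$ \cite{Ser}. Hence if
\[ \frac{3d-6}{2}\leq g\leq\frac{54d-145}{35}, \]
then its quotient by $\mathrm{PGL}_3$ is generically finite over a variety of general type, so it is of general type. In particular these Severi varieties are not unirational, although they do not dominate $M_g$ when the first inequality is strict.
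\end{ex}

\begin{ex}
Assume the Bombieri--Lang conjecture, which states that the rational points of a positive-dimensional variety of general type over a number field are not Zariski dense. Then for $g\geq 37$ and any number field $K$, the curves of genus $g$ defined over $K$ lie in a closed subset of $M_g$ of codimension greater than $(g-37)/18$. Indeed, no positive-dimensional component of the closure of this set can be of general type.
\end{ex}

\section{Divisor classes and averages}\label{sec_classes}

\subsection{The setting}\label{subsec_setting}

Let $\pi$ be the universal curve over $\cM_g$ and $\omega$ its relative dualizing sheaf. We use the following standard facts, see \cite[chapters XIII and XIV]{ACG}.
\begin{itemize}
\item The sheaf $\omega$ is nef, and $\pi_*(c_1(\omega)^2)=\kappa$ is ample on $\Mbar_g$.
\item The bundle $\pi_*\omega^{2}$ is the cotangent bundle of $\cM_g$ with logarithmic poles along the boundary. Its first Chern class is $\lambda+\kappa$.
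\end{itemize}

From now on $g\geq 7$, and we set
\[ u=g-1 . \]
We fix a subvariety $V\subset M_g$ of codimension $c\leq g-3$. Curves with a non-trivial automorphism form a closed subset of codimension $g-2$, so the general curve of $V$ has none. Let $Y$ be a smooth projective variety with a birational morphism onto the closure of $V$ in $\Mbar_g$. A dense open subset $Y^\circ\subset Y$ is isomorphic to an open subset of $V$ made of curves without automorphisms.

Some finite cover of $\Mbar_g$ carries a family of stable curves inducing the covering map \cite[chapter XII]{ACG}. Hence there are a finite Galois cover $p:Y'\to Y$, with $Y'$ normal, and a family of stable curves $\pi:\cC\to Y'$ which over $Y^\circ$ is the pull-back of the universal family. The action of the Galois group extends to $\cC$, because $Y'$ is normal and $\cM_g$ is separated.

\subsection{Averages}

For $m\geq 0$, let $\cC^m$ be the $m$-th fibre power of $\cC$ over $Y'$ and let $W_m=Y'\times_{\cM_g}\cM_{g,m}$. These are projective varieties, flat over $Y'$, and there is a birational morphism $W_m\to\cC^m$. The variety $\cC^m$ is normal. On both we denote by $\omega_i$ the pull-back of $c_1(\omega)$ from the $i$-th factor.

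\begin{defi}
Let $Z$ be a Weil divisor class on $\cC^m$ or on $W_m$, and let $q$ be the projection to $Y$. The \emph{average} of $Z$ is the divisor class on $Y$ given by
\[ \av(Z)=\frac{q_*(\omega_1\cdots\omega_m\cdot Z)}{(2u)^m\deg p}. \]
\end{defi}

On $\cM_{g,m}$, we denote by $\delta_{h:S}$ the class of the divisor of curves with a separating node, one side of which has genus $h$ and carries exactly the markings in $S$.

\begin{lem}\label{lem_av}
\begin{enumerate}
\item If $Z$ is effective, then $\av(Z)\succeq 0$.
\item The pull-back of a divisor class $A$ on $Y'$ has average $p_*A/\deg p$.
\item The pull-back of a divisor class $Z$ on $\cC$ by one of the projections has average $p_*\pi_*(c_1(\omega)\cdot Z)/(2u\deg p)$. In particular $\av(\omega_i)=\kappa/(2u)$.
\item One has $\av(\delta_{0:S})=\kappa/(2u)^2$ if $|S|=2$, and $\av(\delta_{0:S})=0$ if $|S|\geq 3$.
\item For $1\leq h<g/2$, one has $\av(\delta_{h:\varnothing})=\left(1-\frac{2h-1}{2u}\right)^m\delta_h$.
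\end{enumerate}
\end{lem}

\begin{proof}
The classes $\omega_i$ are nef, so for $Z$ effective $\omega_1\cdots\omega_m\cdot Z$ is a limit of effective classes. This gives (1). Points (2) and (3) follow by pushing forward one factor at a time, since $\omega$ has degree $2u$ on the fibres.

If $|S|\geq 3$, the divisor $\delta_{0:S}$ is contracted in $\cC^m$. If $|S|=2$, it maps birationally onto a diagonal isomorphic to $\cC^{m-1}$, on which two of the classes $\omega_i$ coincide. This gives (4).

The map $\cM_{g,m}\to\cM_g$ is flat and projective, so (5) can be computed over $\cM_g$. There $\delta_{h:\varnothing}$ is a reduced component of the pull-back of $\delta_h$. Its general fibre is birational to the $m$-th power of the component of genus $g-h$, and $\omega$ has degree $2u-(2h-1)$ on this component.
\end{proof}

\section{A slope inequality on every subvariety}\label{sec_slope}

\subsection{Pencils on the general curve of $V$}

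For a smooth curve $C$, let $P_d(C)\subset G^1_d(C)$ be the open subset of base point free pencils of degree $d$. Its points are the maps $C\to\PP^1$ of degree $d$, up to the action of $\mathrm{PGL}_2$.

\begin{lem}\label{lem_pencils}
Let $d\geq 1$ and $\rho=2d-g-2$. If $C$ is a general curve of $V$, then every component of $P_d(C)$ has dimension at most
\[ \max\left(\rho,\ \frac{c+\rho}{2}\right). \]
\end{lem}

\begin{proof}
Let $H\to Y^\circ$ be the scheme of maps of degree $d$ from the curves of the family to $\PP^1$, with its reduced structure. By generic smoothness, the locus where $H\to Y^\circ$ is smooth is dense in the fibre over a general point $[C]$. Let $N\subset H^0(C,K_C^2)$ be the conormal space of $V$ at $[C]$. It has dimension $c$.

Let $P$ be a component of $P_d(C)$ of dimension $e>\rho$, let $f$ be a general point of $P$, and let $L=f^*\cO(1)$. The differential $df:T_C\to f^*T_{\PP^1}\simeq L^2$ is a section $w_f$ of $K_C\otimes L^2$, whose divisor is the ramification divisor $R_f$.

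By smoothness, $f$ extends to every first order deformation of $C$ tangent to $V$. Hence the tangent space of $V$ lies in the kernel of $H^1(df):H^1(T_C)\to H^1(L^2)$. By Serre duality,
\begin{equation}\label{eq_conormal}
w_f\cdot H^0(K_C\otimes L^{-2})\subset N .
\end{equation}
Let $a=h^0(K_C\otimes L^{-2})$. The space of maps $C\to\PP^1$ has tangent space $H^0(L^2)$ at $f$. Thus $e+3\leq h^0(L^2)=\rho+3+a$, that is $a\geq e-\rho\geq 1$.

Consider the pairs $(f,D)$, with $f$ in a small dense open subset of $P$ and $D\in|K_C\otimes L^{-2}|$. They form a variety of dimension $e+a-1$. By \eqref{eq_conormal}, the map $(f,D)\mapsto R_f+D$ sends this variety to the linear system $|N|\simeq\PP^{c-1}$.

This map has finite fibres. Indeed $R_f+D$ leaves finitely many choices for $R_f$, and $R_f$ determines $L$ up to $2$-torsion. For fixed $L$, the Wronskian defines a map $\mathrm{Gr}(2,H^0(L))\to|K_C\otimes L^2|$. It is a morphism, because two independent sections have a non-zero Wronskian. It is linear in the Pl\"ucker coordinates, so it is finite.

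We conclude that $e+a\leq c$, and therefore $2e-\rho\leq c$.
\end{proof}

\begin{rk}
The bound is attained when $V$ is the locus of $d$-gonal curves and $\rho<0$. In that case $c=-\rho$ and $P_d(C)$ is finite and non-empty.
\end{rk}

\subsection{The gluing construction}

Let $G=2k-1$ be an odd integer, and let $D_G\subset\cM_G$ be the closure of the locus of smooth curves carrying a $g^1_k$.

\begin{theo}[\cite{HM}, see also \cite{EH}]\label{theo_HM}
The locus $D_G$ is a divisor. Its class is a positive multiple of
\[ (G+3)\lambda-\frac{G+1}{6}\delta_0-\sum_{h\geq 1}h(G-h)\delta_h . \]
\end{theo}

\begin{prop}\label{prop_gluing}
Let $n\geq c$ be such that $G=g+n$ is odd. Let $C$ be a general curve of $V$, and let $x_1,y_1,\dots,x_n,y_n$ be general points of $C$. Then the nodal curve $X$ obtained by gluing $x_i$ to $y_i$ for all $i$ does not belong to $D_G$.
\end{prop}

\begin{proof}
Write $G=2k-1$. Let $1\leq d\leq k$ and $\rho=2d-g-2$. One has
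\[ \rho\leq n-1\qquad\text{and}\qquad n-k+d=\frac{n+1+\rho}{2}. \]
Since $c\leq n$, lemma \ref{lem_pencils} shows that every component of $P_d(C)$ has dimension less than $n-k+d$.

For $I\subset\{1,\dots,n\}$, the tuples $(f,(x_i,y_i)_{i\in I})$ with $f\in P_d(C)$ and $f(x_i)=f(y_i)$ for all $i\in I$ form a space of dimension $\dim P_d(C)+|I|$, if it is not empty. When $|I|\geq n-k+d$, this space does not dominate $C^{2|I|}$. As our points are general, we obtain:
\begin{itemize}
\item[$(\ast)$] no map $f:C\to\PP^1$ of degree $d$, with $1\leq d\leq k$, identifies $n-k+d$ or more of the pairs $(x_i,y_i)$.
\end{itemize}

Assume now that $[X]\in D_G$. The curve $X$ is integral, and the relative compactified Jacobian of a family of integral curves is proper \cite{AK}. By semicontinuity, $X$ carries a torsion free sheaf $F$ of rank one with $\chi(F)=k+1-G$ and $h^0(F)\geq 2$. Let $X'\to X$ be the normalization of the $j$ nodes at which $F$ is not locally free. Then $F$ is the direct image of a line bundle of degree $k-j$ on $X'$.

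Take two independent sections of this line bundle, and let $j'$ be the number of nodes of $X'$ at which both vanish. Their ratio is a map $f:C\to\PP^1$ of degree $d$, with $1\leq d\leq k-j-2j'$. It identifies the pairs lying over the other $n-j-j'$ nodes of $X'$. Since $n-j-j'\geq n-k+d$, this contradicts $(\ast)$.
\end{proof}

\subsection{The inequality}

\begin{theo}\label{theo_slope}
Let $n\geq c$ be such that $G=g+n$ is odd. On $Y$ one has
\[ \left(6+\frac{12}{G+1}\right)\lambda+\left(\frac nu+\frac{n^2}{2u^2}\right)\kappa\ \succeq\ \delta+\sum_{h=1}^3\beta_h\delta_h, \]
where
\[ \beta_h=\left(\frac{6h(G-h)}{G+1}-1\right)\left(1-\frac{2h-1}{2u}\right)^{2n}\geq 0 . \]
\end{theo}

\begin{proof}
Set $s=6+12/(G+1)$ and $b_h=6h(G-h)/(G+1)$. By theorem \ref{theo_HM}, the class of $D_G$ is a positive multiple of
\[ s\lambda-\delta-\sum_{h\geq1}(b_h-1)\delta_h , \]
and $b_h\geq 1$ for all $h$. Let $\xi:W_{2n}\to\cM_G$ be the gluing map. By proposition \ref{prop_gluing} its image is not contained in $D_G$, so $\xi^*D_G$ is effective.

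The standard formulas for gluing and forgetful maps \cite[chapter XVII]{ACG} give
\[ \xi^*\lambda=\lambda,\qquad \xi^*\delta=\delta+\sum_{|S|\geq2}\delta_{0:S}-\sum_{i=1}^{2n}\psi_i,\qquad \psi_i=\omega_i+\sum_{S\ni i,\ |S|\geq 2}\delta_{0:S}, \]
where $\lambda$ and $\delta$ on the right-hand sides are pulled back from $\cM_g$. Hence
\[ \xi^*\delta=\delta-\sum_{i=1}^{2n}\omega_i-\sum_{|S|\geq 2}(|S|-1)\delta_{0:S}, \]
and by lemma \ref{lem_av}
\[ \av(\xi^*\delta)=\delta-\left(\frac nu+\frac{n(2n-1)}{4u^2}\right)\kappa . \]
For $h\geq 1$ the divisor $\xi^*\delta_h$ is effective, because the general glued curve is irreducible. For $h\leq 3$ it contains $\delta_{h:\varnothing}$, since a tail without markings is still a tail after the gluing. Averaging $\xi^*D_G$, we get from lemma \ref{lem_av}
\[ s\lambda+\left(\frac nu+\frac{n(2n-1)}{4u^2}\right)\kappa-\delta-\sum_{h=1}^3\beta_h\delta_h\ \succeq\ 0 . \]
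The result follows because $\kappa\succeq 0$.
\end{proof}

\section{The canonical class}\label{sec_canonical}

\subsection{Inertia along a divisor}

Let $B$ be a prime divisor of $Y$, and $B'$ a prime divisor of $Y'$ above it, with ramification index $r$. The inertia group of $B'$ is cyclic. We choose a generator $\sigma$ and a local parameter $t$ along $B'$ such that $\sigma^*t=\zeta t$, where $\zeta=e^{2\pi i/r}$. Then $\sigma$ acts on the fibre $C_B$ of $\cC$ over a general point of $B'$.

We attach the following numbers to $B$. They do not depend on the choices.
\begin{itemize}
\item The eigenvalues of $\sigma$ on $H^0(C_B,\omega^2)$ are $\zeta^{a_1},\dots,\zeta^{a_{3g-3}}$, with $0\leq a_j<r$. We set $\age(B)=\sum_j a_j/r$.
\item We denote by $m(B)$ the degree of $\omega$ on the union of the components of $C_B$ on which $\sigma$ is not the identity.
\item We set $\tau=\delta_1+2\delta_2+3\delta_3$, and we denote by $\mu(B)$ the coefficient of $B$ in the effective divisor $\delta+5\tau$ of $Y$.
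\end{itemize}
We say that $B$ is \emph{bad} if $C_B$ is singular or if $\sigma$ acts non-trivially on $C_B$. Bad divisors are disjoint from $Y^\circ$, so there are finitely many of them.

\begin{lem}\label{lem_bad}
If $B$ is bad, then
\[ \mu(B)\geq 1\qquad\text{or}\qquad \mu(B)+\age(B)\geq 1+\frac{m(B)}{36}. \]
\end{lem}

\begin{proof}
Restrict the family to a small $\sigma$-stable disc transverse to $B'$. Near a node $x$ of $C_B$ it has an equation $z_1z_2=t^{N}$, and we set $\ell(x)=N/r$. Then $\mu(B)=\sum_x w(x)\ell(x)$, where $w(x)=1+5h$ if $x$ cuts off a tail of genus $h\leq 3$, and $w(x)=1$ otherwise.

Suppose that $\sigma$ fixes $x$ and its two branches. The product of its eigenvalues on the two cotangent lines is then $\zeta^N=e^{2\pi i\ell(x)}$. Thus, if $\sigma$ is the identity on one branch and has order $e$ on the other, then $\ell(x)$ is a positive multiple of $1/e$.

If $\sigma$ is the identity of $C_B$, then $C_B$ has a node and we get $\mu(B)\geq 1$. Otherwise the statement is lemma \ref{lem_age}.
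\end{proof}

\subsection{A lower bound for $K_Y$}

\begin{prop}\label{prop_canonical}
If $18c\leq u$, then
\[ K_Y\ \succeq\ \left(2-\frac cu\right)\kappa-11\lambda-5\tau . \]
\end{prop}

\begin{proof}
We only need first Chern classes, so sheaves on $Y$ and $Y'$ are considered outside closed subsets of codimension two. Let $E$ be the sum of the bad divisors, and let $I$ be the set of bad divisors with $\mu(B)<1$. Let $\cF=\pi_*\omega^2$, a vector bundle on $Y'$.

The differential of the moduli map $Y'\to\cM_g$ sends a section $q$ of $\cF$ to a $1$-form $\alpha(q)$ on $Y'$, with at most logarithmic poles along the locus of singular curves. The map $\alpha$ is Galois equivariant. It is generically surjective, and its kernel has rank $c$.

\medskip\noindent\emph{Step 1: enlarging $\cF$.}
Let $B$, $B'$, $r$, $\sigma$ and $t$ be as above. At the generic point of $B'$, the module $\cF$ has a basis $q_1,\dots,q_{3g-3}$ with $\sigma^*q_j=\zeta^{a_j}q_j$.

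If $B$ is not bad, then all the $a_j$ vanish. The forms $\alpha(q_j)$ are regular and $\sigma$-invariant, so they belong to $p^*\Omega_Y$.

If $B$ is bad, then $\alpha(q_j)$ belongs to $\Omega_{Y'}(\log B')=p^*\Omega_Y(\log B)$. This module has a $\sigma$-invariant basis. In such a basis the coordinates of $\alpha(q_j)$ are regular functions with eigenvalue $\zeta^{a_j}$, so they are divisible by $t^{a_j}$.

Let $\cG\supset\cF$ be the sheaf which has basis $(t^{-a_j}q_j)_j$ along each divisor above an element of $I$, and which equals $\cF$ elsewhere. We have shown that $\alpha$ extends to a map $\cG\to p^*\Omega_Y(\log E)$. Moreover
\[ c_1(\cG)=p^*\Big(\lambda+\kappa+\sum_{B\in I}\age(B)B\Big). \]
Let $\cN\subset\cG$ be the kernel of $\alpha$, and let $\nu=p_*c_1(\cN)/\deg p$. Since $\cG/\cN$ is a subsheaf of full rank of $p^*\Omega_Y(\log E)$, we have
\begin{equation}\label{eq_K}
K_Y+E\ \succeq\ \lambda+\kappa+\sum_{B\in I}\age(B)B-\nu .
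\end{equation}

\noindent\emph{Step 2: poles of the sections of $\cG$.}
Let $B\in I$, and let $T$ be a component of $\pi^{-1}(B')$. The fibres of $\pi$ are reduced, so $t$ is a local parameter along $T$. Hence $t^{-a_j}q_j$, seen as a rational section of $\omega^2$ on $\cC$, has a pole of order less than $r$ along $T$.

Suppose that $\sigma$ is the identity on $T$. Then $\omega^2$ has a $\sigma$-invariant generator at the generic point of $T$. The coefficient of $q_j$ on this generator has eigenvalue $\zeta^{a_j}$, so it is divisible by $t^{a_j}$. In this case $t^{-a_j}q_j$ has no pole along $T$.

Let $Z=\sum rT$, where the sum runs over the divisors $B'$ above the elements of $I$, and over the components $T$ of $\pi^{-1}(B')$ on which the corresponding $\sigma$ is not the identity. Then
\[ \cG\subset\pi_*\big(\omega^2(Z)\big)\qquad\text{and}\qquad \pi_*(c_1(\omega)\cdot Z)=p^*\sum_{B\in I}m(B)B . \]

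\noindent\emph{Step 3: bounding $\cN$.}
If $c=0$, then $\nu=0$. Otherwise, to a local basis $s_1,\dots,s_c$ of $\cN$ we associate the determinant $\det(s_a(z_b))_{a,b}$ on $\cC^c$. It is not identically zero, because the $s_a$ are linearly independent on a general fibre. A change of basis multiplies it by the determinant of the change of basis. By step 2 its poles are bounded by $Z_1+\dots+Z_c$, where $Z_b$ is the pull-back of $Z$ by the $b$-th projection. Since $\cC^c\to Y'$ is flat, subsets of codimension two of $Y'$ play no role, and the class
\[ \sum_{b=1}^c(2\omega_b+Z_b)-c_1(\cN) \]
is effective on $\cC^c$. By lemma \ref{lem_av},
\begin{equation}\label{eq_N}
\frac cu\,\kappa+\frac{c}{2u}\sum_{B\in I}m(B)B\ \succeq\ \nu .
\end{equation}

\noindent\emph{Step 4: conclusion.}
As $c/(2u)\leq 1/36$, inequalities \eqref{eq_K} and \eqref{eq_N} give
\[ K_Y\ \succeq\ \lambda+\left(1-\frac cu\right)\kappa-E+\sum_{B\in I}\left(\age(B)-\frac{m(B)}{36}\right)B . \]
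By lemma \ref{lem_bad} and the definition of $I$, the sum of the last two terms is at least $-\delta-5\tau$, coefficient by coefficient. It remains to substitute $\delta=12\lambda-\kappa$.
\end{proof}

\subsection{The main theorem}

\begin{theo}\label{theo_main}
Let $V\subset M_g$ be a subvariety of codimension $c$. If $g\geq 18c+37$, then $V$ is of general type.
\end{theo}

\begin{proof}
We have $u\geq 18c+36$. Choose $n\in\{c,c+1\}$ such that $G=g+n$ is odd. Then $G\geq 37$ and $n/u\leq 1/18$. By Bernoulli's inequality, the coefficients of theorem \ref{theo_slope} satisfy
\[ \beta_h\geq\left(\frac{6h(37-h)}{38}-1\right)\left(1-\frac{2h-1}{18}\right). \]
This gives $\beta_1\geq 4$, $\beta_2\geq 8$ and $\beta_3\geq 10$, so $\beta_h\geq 3h$ for $h\leq 3$. Set
\[ y=\frac nu+\frac{n^2}{2u^2}\qquad\text{and}\qquad\gamma=6-\frac{12}{G+1}. \]
With $\delta=12\lambda-\kappa$, theorem \ref{theo_slope} gives
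\[ (1+y)\kappa\ \succeq\ \gamma\lambda+3\tau . \]
We multiply by $11/\gamma$. Since $33/\gamma\geq 5$ and $\tau$ is effective, we obtain
\[ \frac{11(1+y)}{\gamma}\,\kappa\ \succeq\ 11\lambda+5\tau . \]
Together with proposition \ref{prop_canonical}, this shows that
\[ K_Y\ \succeq\ \frac{\eta}{\gamma}\,\kappa,\qquad\text{where}\quad \eta=\left(2-\frac cu\right)\gamma-11(1+y). \]
Now $G+1>u$, and $11y\leq 12n/u$ because $n/u\leq 1/18$. Hence
\[ \eta\ \geq\ 1-\frac{6c}{u}-\frac{24}{G+1}-11y\ >\ 1-\frac{6c+24+12n}{u}\ \geq\ 1-\frac{18c+36}{u}\ \geq\ 0 . \]
The class $\kappa$ is ample on $\Mbar_g$, and $Y$ is birational onto its image. So $\kappa$ is big on $Y$, and therefore $K_Y$ is big.
\end{proof}

\section{Some lemmas on automorphisms of stable curves}\label{sec_lemmas}

In this section $C$ is a stable curve of genus $g\geq 7$, and $\sigma$ is a non-trivial automorphism of $C$. An irreducible component is \emph{fixed} if $\sigma$ is the identity on it. A \emph{piece} is a connected component of the union of the other irreducible components. For a piece $\Sigma$ we use the following notations:
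\begin{itemize}
\item $h$ is its arithmetic genus;
\item $b$ is the number of its \emph{boundary nodes}, which are the nodes joining it to a fixed component;
\item $m(\Sigma)=2h-2+b$ is the degree of $\omega_C$ on $\Sigma$;
\item $f$ is the number of fixed points of $\sigma$ on $\Sigma$ which are smooth points of $C$, and $\theta_1,\dots,\theta_f$ are the rotation angles at these points;
\item $s$ is the number of nodes of $\Sigma$ whose two branches are exchanged by $\sigma$.
\end{itemize}
Boundary nodes are fixed by $\sigma$, and $b=0$ only if $\Sigma=C$. Hence every piece is $\sigma$-stable. We set
\[ \Theta(\Sigma)=\frac32\,m(\Sigma)+\sum_{j=1}^f\left(\frac12+\cos\theta_j\right)-s . \]

\begin{lem}\label{lem_trace}
\begin{enumerate}
\item One has $3g-3-\re\tr\big(\sigma\,|\,H^0(C,\omega_C^2)\big)=\sum_\Sigma\Theta(\Sigma)$.
\item Every piece satisfies $h\geq 1$ and $\Theta(\Sigma)\geq m(\Sigma)+b-2$.
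\end{enumerate}
\end{lem}

\begin{proof}
We use the holomorphic Lefschetz formula \cite{AB}. For a non-trivial automorphism of finite order of a smooth connected projective curve, and a linearized line bundle, the trace on $H^0-H^1$ is $\sum_x\chi_x/(1-\epsilon_x)$. Here $x$ runs over the fixed points, and $\chi_x$ and $\epsilon_x$ are the eigenvalues on the fibre and on the cotangent line. For $\epsilon=e^{i\theta}\neq 1$ one has
\[ \re\frac{1}{1-\epsilon}=\frac12\qquad\text{and}\qquad\re\frac{\epsilon^2}{1-\epsilon}=-\frac12-\cos\theta . \]

(1) Let $\phi$ be the normalization map of $C$, and consider the exact sequence
\[ 0\to\omega_C^2\to\phi_*\phi^*\omega_C^2\to\bigoplus_{\text{nodes}}\C\to 0 . \]
At a fixed node, $\sigma$ acts trivially on the fibre of $\omega_C^2$. So it acts on the corresponding summand $\C$ by $1$ if it preserves the branches, and by $-1$ if it exchanges them.

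On the normalization, a fixed component $T$ with $b_T$ branches of nodes contributes its Euler characteristic, which is $\frac32\deg(\omega_C|_T)+\frac12b_T$. On the other components, a fixed branch of a node contributes $\frac12$ to the real part of the trace, and any other fixed point contributes $-\frac12-\cos\theta_j$. For a node with two fixed branches, the two terms $\frac12$ cancel with the summand $\C$. Since $H^1(\omega_C^2)=0$, we get
\[ \re\tr\big(\sigma\,|\,H^0(\omega_C^2)\big)=\frac32\sum_{T\text{ fixed}}\deg(\omega_C|_T)+\sum_\Sigma\Big(s-\sum_{j=1}^f\big(\tfrac12+\cos\theta_j\big)\Big). \]
We subtract this from $3g-3=\frac32\deg\omega_C$.

(2) The same computation for the sheaf $\cO_\Sigma$ on the curve $\Sigma$ gives
\[ \frac{f+b}{2}+s=1-\re\tr\big(\sigma\,|\,H^1(\cO_\Sigma)\big)\leq 1+h . \]
If $h=0$ this gives $b\leq 2$, which contradicts stability. Moreover
\[ \Theta(\Sigma)\geq\frac32\,m(\Sigma)-\frac f2-s\geq\frac32\,m(\Sigma)-1-h+\frac b2=m(\Sigma)+b-2 . \qedhere \]
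\end{proof}

\begin{lem}\label{lem_age}
Suppose that each node $x$ of $C$ is given a number $\ell(x)>0$, with $\ell(x)\geq 1/e$ whenever $x$ joins a fixed component to a component on which $\sigma$ has order $e$. Let $\mu=\sum_xw(x)\ell(x)$, where $w(x)=1+5h$ if $x$ cuts off a tail of genus $h\leq 3$, and $w(x)=1$ otherwise. Let $e^{2\pi i\alpha_j}$, with $0\leq\alpha_j<1$, be the eigenvalues of $\sigma$ on $H^0(C,\omega_C^2)$. Then
\[ \mu\geq 1\qquad\text{or}\qquad\mu+\sum_j\alpha_j\geq 1+\frac1{36}\sum_\Sigma m(\Sigma). \]
\end{lem}

\begin{proof}
For $\theta\geq 0$ one has $1-\cos\theta\leq\frac34\theta$. As $\frac34\cdot2\pi<5$, lemma \ref{lem_trace} gives
\[ \sum_j\alpha_j\geq\frac15\sum_j(1-\cos2\pi\alpha_j)=\frac15\sum_\Sigma\Theta(\Sigma). \]
Let $\ell(\Sigma)$ be the sum of $\ell(x)$ over the boundary nodes of $\Sigma$. There is at least one piece, and distinct pieces have distinct boundary nodes. So it suffices to prove, for each piece, that either $\mu\geq 1$ or
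\begin{equation}\label{eq_piece}
\ell(\Sigma)+\frac{\Theta(\Sigma)}{5}\geq 1+\frac{m(\Sigma)}{36}.
\end{equation}

By lemma \ref{lem_trace}, inequality \eqref{eq_piece} holds as soon as $31\,m(\Sigma)\geq 36(7-b)$. This is true for $b=0$, since then $m(\Sigma)=2g-2\geq 12$. As $h\geq 1$, the only remaining cases are
\[ (h,b)\in\{(1,1),\ (2,1),\ (3,1),\ (1,3),\ (1,2),\ (2,2)\}. \]

Let $T$ be a component of $\Sigma$ containing a boundary node, $h'$ its geometric genus, and $e$ the order of $\sigma$ on $T$. The automorphism $\sigma$ fixes a point of the normalization of $T$. If $h'\geq 1$, then $e\leq 4h'+2$. For $h'\geq2$ this is Wiman's bound \cite{Wim}. If $h'=0$, then the normalization has at least three special points. One of them has an orbit of size $e$, which does not contain the boundary node. Hence $e\leq\deg(\omega_C|_T)+1\leq 2h-1+b$. In all six cases we get $e\leq 4h+2$.

\medskip\noindent\emph{The case $b=1$.} The boundary node cuts off a tail of genus $h\leq 3$, so $\mu\geq(1+5h)/(4h+2)\geq 1$.

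\medskip\noindent\emph{The case $(h,b)=(1,3)$.} We have $m(\Sigma)=3$, $\ell(\Sigma)\geq 3/6$ and $\Theta(\Sigma)\geq 4$, so \eqref{eq_piece} holds.

\medskip\noindent\emph{The case $b=2$ and $h\in\{1,2\}$.} We have $m(\Sigma)=2h$ and $\Theta(\Sigma)\geq 2h$. The right-hand side of \eqref{eq_piece} is $19/18$ for $h=1$, and $10/9$ for $h=2$. If $e\leq 3h$ at both boundary nodes, the left-hand side is at least $\frac{2}{3h}+\frac{2h}{5}$. This equals $16/15$ for $h=1$ and $17/15$ for $h=2$, so \eqref{eq_piece} holds.

Assume now that $e>3h$ for some $T$ as above. The bounds on $e$ force $h'=h$. Then $T$ is smooth, and the rest of $\Sigma$ consists of rational trees, each attached to $T$ at one point. By stability such a tree would contain two boundary nodes, whereas one of the two lies on $T$. Hence $\Sigma=T$.

Three fixed points on $T$ would give $e\leq 2h+1\leq 3h$ by the Riemann--Hurwitz formula. So the boundary nodes are the only fixed points, and $\Theta(\Sigma)=3h$. For $h=2$ we get $\Theta(\Sigma)/5=6/5\geq 10/9$. For $h=1$ we have $e=4$, since an automorphism of order $6$ of an elliptic curve has only one fixed point. The left-hand side of \eqref{eq_piece} is then at least $\frac12+\frac35\geq\frac{19}{18}$.
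\end{proof}

\end{document}
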